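\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools, amssymb, amsthm, fullpage}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
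\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ell}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Rloc}{R_{\mathrm{loc}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[On Jannsen's conjecture in the non-ordinary case]{On Jannsen's vanishing conjecture for self-dual automorphic Galois representations in the non-ordinary case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be the $p$-adic Galois representation attached to an essentially self-dual, regular algebraic cuspidal representation of $\GL_n$ over a totally real field. Jannsen conjectured that the second Galois cohomology group of $V(j)$ vanishes once $j$ exceeds the Hodge--Tate weights of $V$ by at least $2$. We prove this, for every such $j$, when $p$ is odd and $V$ is potentially diagonalisable above $p$, under an irreducibility hypothesis and a determinant condition in the even orthogonal case. Nothing is assumed about the residual representation.

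It follows that Jannsen's conjecture holds, in this range of twists, for all powers of a non-CM elliptic curve over a totally real field at every odd prime, and for any symmetric power of a non-CM Hilbert modular form at all but finitely many primes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the results}

Let $X$ be a smooth projective variety over a number field $F$. Let $S$ be a finite set of finite places containing the $p$-adic places and those of bad reduction, and $G_{F,S}$ the Galois group of the maximal extension unramified outside $S$ and $\infty$. Jannsen \cite[Conjecture 1]{Jan} has conjectured that
\begin{equation}\label{eq:jannsen}
 H^2\bigl(G_{F,S}, H^i(X_{\overline F},\Q_p(j))\bigr)=0\qquad\text{for all } j>i+1 .
\end{equation}
For $i=0$ this is a theorem of Soul\'e \cite{Sou}. For $i>0$ the usual approach is through Euler systems. Kato's work \cite{Kato} gives the vanishing for the motive of a newform over $\Q$ for all but finitely many $j$, and there are similar results for CM elliptic curves; see \cite{Bars}, which also treats primes satisfying a regularity condition. To reach a \emph{given} $j$ in this way one must show that a $p$-adic regulator, or a non-critical $p$-adic $L$-value, is non-zero. This is why the vanishing of $H^2$ appears as a hypothesis in \cite{Kings}, for example.

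In this paper we prove \eqref{eq:jannsen}, with no exceptional twists, for a class of representations of arbitrary rank. Let $F$ be totally real and let $\pi$ be a regular algebraic, cuspidal, essentially self-dual automorphic representation of $\GL_n(\mathbb A_F)$. Its $p$-adic Galois representation $V$ preserves a perfect pairing up to a character $\mu$. Either $\mu$ is totally odd and the pairing is alternating, or $\mu$ is totally even and the pairing is symmetric. We give the cyclotomic character $\epsilon$ Hodge--Tate weight $-1$, so that the weights of $H^i(X_{\overline F},\Q_p)$ lie in $[0,i]$.

\begin{thmintro}[Vanishing of $H^2$]\label{thm:main}
Let $p$ be odd, and suppose that:
\begin{enumerate}[(i)]
 \item $V$ is irreducible as a representation of $G_{F(\zeta_{p^\infty})}$;
 \item at each place above $p$, $V$ is either potentially diagonalisable or ordinary;
 \item if $n$ is even, then $\det V=\mu^{n/2}$.
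\end{enumerate}
Let $S$ be a finite set containing the $p$-adic places and the places where $V$ ramifies, and let $h$ be the largest Hodge--Tate weight of $V$. Then
\[ H^2(G_{F,S},V(j))=0\qquad\text{for every } j\ge h+2 . \]
\end{thmintro}

Potential diagonalisability is defined in \cite[\S1.4]{BLGGT}; for a given $\pi$ it holds for all but finitely many $p$. By \emph{ordinary} we mean upper triangular, with de Rham diagonal characters whose labelled Hodge--Tate weights strictly increase. Condition (iii) is automatic when the pairing is alternating. By the Euler characteristic formula, the theorem also shows that $H^1(G_{F,S},V(j))$ has dimension $\sum_{v\mid\infty}\dim V(j)^{c_v=-1}$, as the conjectures of Bloch and Kato predict.

\begin{thmintro}[Powers of an elliptic curve]\label{thm:elliptic}
Let $\Ell$ be an elliptic curve without complex multiplication over a totally real field. Then \eqref{eq:jannsen} holds for every power $X=\Ell^k$, every degree $i$, and every odd prime $p$.
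\end{thmintro}

\begin{thmintro}[Almost all primes]\label{thm:almostall}
Suppose that $V$ is a fixed symmetric power of the representation attached to a non-CM cohomological Hilbert newform, or that $V$ is attached to a $\pi$ as above with a twist of the Steinberg representation as a local component. Then the conclusion of Theorem \ref{thm:main} holds for all but finitely many $p$.
\end{thmintro}

We do not treat $p=2$. Jannsen also predicts vanishing in a second range, $i+1>2j$, about which we prove nothing.

\subsection{Strategy of the proof}

Put $W=V^\vee(1-j)$. By duality, we have to show that a class in $H^1(F,W)$ which is trivial above $p$ is zero. Ribet's method constructs cohomology classes from an irreducible family through a reducible point; we run it backwards.

Suppose that a non-zero class exists. The reducible representation $\rho_0=1\oplus W\oplus\mu_W$, where $\mu_W$ is the multiplier of $W$, can then be deformed inside each of two opposite parabolic subgroups. These two loci meet in a set which is too small for Grothendieck's connectedness theorem, so $\rho_0$ must also have a generically irreducible deformation (\S\ref{sec:reducible}). We then show that a suitable tensor product of this deformation lies, over a larger field, in a Hida family on a definite unitary group. Specialising at $\rho_0$ gives a classical automorphic form whose Satake parameters are not those of any unitary representation, which is absurd.

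The automorphy statement raises two difficulties: the residual representation is necessarily reducible, and the family is ordinary only with respect to a parabolic subgroup. We deal with the first using two tools:
\begin{itemize}
 \item after a solvable base change, any two congruent representations with large image can be joined, inside a patched deformation space, to a common irreducible point of characteristic $p$ (\S\ref{sec:link});
 \item a lemma on supports allows us to patch with modules which are not finitely generated (\S\ref{sec:patch}).
\end{itemize}
For the second difficulty we apply these tools twice, following the pattern of \cite{BLGGT}. The first application uses Taylor's method of avoiding Ihara's lemma \cite{Tay} to construct an ordinary automorphic lift with prescribed ramification. The second uses Harris's tensor product trick \cite{Har} to pass from this lift to our family.

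The use of connectedness and of characteristic $p$ points goes back to Skinner and Wiles \cite{SW}. Patching up to bounded torsion is due to Pan \cite{Pan} and Newton--Thorne \cite{NT}, building on Scholze's use of ultrafilters. The closest automorphy theorems are in rank $2$. From Thorne \cite{Tho26} we take the idea of applying Hensel's lemma with constants that depend only on the image of Galois. Dotto and Thorne \cite{DT} work with patched Galois groups, as we do, and record Pan's suggestion of using primes which lie over the maximal ideal of the local lifting ring. The residually reducible theorems of \cite{Tho15, ANT} in higher rank require a Steinberg place and conjugate self-dual constituents, so they cannot apply to $\rho_0$.

\section{Polarised representations and local conditions}

\subsection{Notation and preliminaries}

Fix an odd prime $p$ and an isomorphism $\Qb\cong\mathbb C$. Let $E/\Q_p$ be a finite extension, enlarged whenever convenient, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $k$. The letter $K$ denotes an imaginary CM field, $K^+$ its maximal totally real subfield, and $d=[K^+:\Q]$. If a place $v$ of $K^+$ splits in $K$, we fix a place above it, with completion $K_v$, decomposition group $G_v$ and residue cardinality $q_v$.

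A \emph{solvable base change} replaces $K$ by its composite with a solvable totally real extension of $K^+$. This extension can be chosen disjoint from any given finite extension, with arbitrarily large completions at finitely many given places \cite[Lemma 4.1.2]{CHT}. A compact $p$-adic Lie group has open Frattini subgroup, so we can also leave the image of $G_{K^+}$ in any given such group unchanged.

A \emph{polarised representation} over a ring $A$ is a homomorphism $r\colon G_{K^+}\to\cG_N(A)$ with totally odd multiplier $\nu$, such that $G_K$ is the preimage of the identity component. Here $\cG_N$ is the group of \cite[\S2.1]{CHT}. Equivalently, it is a representation $\rho$ of $G_K$ on $A^N$ with a perfect symmetric pairing satisfying $\langle\rho(g)x,\rho(g^c)y\rangle=\nu(g)\langle x,y\rangle$. The group $G_{K^+}$ acts on $\ad r=M_N(A)$, and the invariants of a complex conjugation have rank $N(N-1)/2$.

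We call $\rho$ \emph{automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_N(\mathbb A_K)$. Such representations, like the $V$ of the introduction, are polarised and de Rham with distinct Hodge--Tate weights. They are pure and satisfy local--global compatibility at every finite place \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}.

\begin{lemma}\label{lem:lattice}
Two polarised representations over $\Qb$ with the same multiplier, whose restrictions to $G_K$ have the same semisimplified reduction, can be conjugated into $\cG_N(\cO)$ so that their reductions are equal.
\end{lemma}

\begin{proof}
Conjugate $r$ into $\cG_N(\cO)$ \cite[Lemma 2.1.5]{CHT}. By the Hilbert--Mumford criterion, $\bar r$ tends along some cocharacter of $\GL_N$ to a homomorphism with closed orbit, and this is semisimple on $G_K$. Lift the cocharacter, and conjugate $r$ by its value at an element of small positive valuation. This replaces $\bar r$ by the limit. Finally, two polarisations of one representation over $\bar k$ differ by a self-adjoint automorphism, and some polynomial in this automorphism is a square root of it.
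\end{proof}

\begin{definition}
Let $\rho$ be a representation of $G_K$ in characteristic $0$. An element is \emph{regular} if its image has distinct eigenvalues. We say that $\rho$ is
\begin{itemize}
 \item \emph{connected} if it is absolutely irreducible and the Zariski closure of its projective image is connected and contains a regular element;
 \item \emph{large} if it is absolutely irreducible on $G_{K(\zeta_{p^\infty})}$, and regular elements are dense in this group.
\end{itemize}
\end{definition}

The projective monodromy group of a connected representation is semisimple. So a connected representation is large, and remains connected over any finite extension. A semisimple representation which is Steinberg at some place is connected. Indeed, its monodromy group contains a principal $\SL_2$; and every component contains an element centralising this $\SL_2$, which must be a scalar.

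\subsection{Local lifting rings}

Let $R_v^\square$ be the ring classifying lifts of the trivial representation $G_v\to\GL_N(k)$.

Suppose that $v\nmid p$ and $q_v\equiv1\bmod p$. Given an $N$-tuple $\chi$ of characters of $\cO_{K_v}^\times$ of $p$-power order, let $R_v^\chi$ be the quotient of $R_v^\square$ on which inertia has characteristic polynomial $\prod(X-\chi_i)$.

Suppose that $v\mid p$. A \emph{shape} is a decomposition $N=n_1+n_2+\cdots$ into blocks, together with $N$ distinct Hodge--Tate weights for each embedding $\tau$ of $K_v$, allotted to the blocks in increasing order. It is \emph{ordinary} if every $n_i=1$. Let $\Lambda_v$ be the completed group algebra of $\prod_{n_i=1}\cO_{K_v}^\times/\mathrm{torsion}$.
\begin{itemize}
 \item If $n_i=1$, let $\psi_i$ be the character of inertia obtained by multiplying the $i$-th tautological character by a crystalline character with the $i$-th weights. We assume that $\psi_i$ is residually trivial.
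 \item If $n_i>1$, let $J_i\subset\cO[[G_v]]$ be the common annihilator of the crystalline representations with the weights of the $i$-th block.
\end{itemize}
The finite quotients of a lattice killed by $J_i$ are subquotients of sums of such crystalline lattices. So by Liu's theorem \cite{Liu}, applied to twists by crystalline characters, the lattice is crystalline and its $\tau$-weights lie in the range of those of the $i$-th block.

A representation of $G_v$ over a $\Lambda_v$-algebra \emph{has the given shape} if it has a stable flag with pieces $\gr_i$ of rank $n_i$, such that inertia acts on $\gr_i$ by $\psi_i$ if $n_i=1$, and $J_i$ kills $\gr_i$ otherwise. Such flags are parametrised by a projective scheme, so this is a closed condition on geometric points. Let $R_v$ be the corresponding reduced quotient of $R_v^\square\hat\otimes\Lambda_v$. The \emph{expected dimensions} of $R_v^\chi$ and $R_v$ are
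\[ 1+N^2\qquad\text{and}\qquad \dim\Lambda_v+N^2+[K_v:\Q_p]\,N(N-1)/2 . \]

\begin{proposition}[{\cite[Proposition 3.1]{Tay}, \cite[\S3.3]{Tho15}}]\label{prop:local}
\leavevmode
\begin{enumerate}[(a)]
 \item The ring $R_v^\chi/\varpi$ does not depend on $\chi$. If the $\chi_i$ are distinct, then $\Spec R_v^\chi$ is geometrically irreducible. Each generic point of $\Spec R_v^1/\varpi$ lies on a unique component of $\Spec R_v^1$.
 \item If the shape is ordinary and $[K_v:\Q_p]>N(N+1)/2+1$, then $\Spec R_v$ is geometrically irreducible.
\end{enumerate}
In these cases every component has the expected dimension and generic characteristic $0$.
\end{proposition}

\begin{lemma}\label{lem:locallink}
Let $b_1,b_2\colon G_v\to\GL_N(\cO)$ be continuous, and suppose that one of the following holds.
\begin{enumerate}[(a)]
 \item $v\nmid p$, the monodromy operators of $b_1$ and $b_2$ are conjugate, and $b_2$ is pure.
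 \item $v\mid p$, and $b_1,b_2$ have stable flags with the block sizes of a given shape. The pieces of $b_2$ are de Rham with the weights of the shape. For $n_i>1$, the pieces $\gr_ib_1$ and $\gr_ib_2$ are potentially crystalline, and potentially lie on a common component of a crystalline lifting ring. If the shape is not ordinary, then for both representations $\Hom(\gr_i,\gr_j(1))=0$ for $i<j$, over every finite extension.
\end{enumerate}
Then, over any sufficiently large finite extension of $K_v$, the point $b_2$ lies on a unique component of $\Spec R_v^1$ (resp.\ $\Spec R_v$). This component has the expected dimension and contains $b_1$.
\end{lemma}

\begin{proof}
A family of representations depending polynomially on a parameter $t$ gives, on a small enough open subgroup, a lift of the trivial representation over $\cO[[pt]]$. Its members at $t=0$ and $t=1$ then lie on a common component. Since $\SL_N$ is generated by unipotent one-parameter subgroups, this applies to any two conjugate representations.

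(a) We may therefore assume that inertia acts unipotently, that the monodromy operators are equal, and that the two Frobenius matrices are close to $1$. The line joining these matrices gives a family joining $b_1$ and $b_2$. Purity gives $H^2(G_v,\ad b_2)=0$, so $R_v^\square$ is regular at $b_2$, of the expected dimension.

(b) Over a large extension, the characters of inertia involved take values in $1+p\cO$. They are then trivial on torsion, so they define points of $\Lambda_v$. For ordinary shapes we conclude by Proposition \ref{prop:local}.

Otherwise, consider the scheme of lifts equipped with a flag. By local duality, at a point of characteristic $0$ where the groups $\Hom(\gr_i,\gr_j(1))$ vanish, it is formally smooth over the product of the lifting spaces of the blocks. These are regular \cite{Kis}, so the scheme is regular of the expected dimension at that point. Among such points, lying on a common component is thus a transitive relation. Each $b_i$ is joined to its associated graded by conjugating with a cocharacter. The two graded representations are joined block by block, since the characters vary in a polydisc. Finally, Hodge--Tate weights show that $b_2$ has only one flag of the given shape, so it lies on only one component of $\Spec R_v$.
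\end{proof}

\section{Deformations of a reducible representation}\label{sec:reducible}

In this section we turn a non-zero cohomology class into an irreducible family.

\subsection{Statement}

Let $W$ be a representation satisfying the hypotheses of Theorem \ref{thm:main}, of dimension $n\ge2$, whose Hodge--Tate weights are all positive. From now on $\mu$ denotes the multiplier of $W$, and $w$ its motivic weight. The Hodge--Tate weights are distinct and symmetric about $w/2$, so they lie in $[1,w-1]$ and $w\ge n+1\ge3$. We make the following assumption, which we shall eventually refute.
\begin{equation}\label{eq:assume}
 \text{There is a non-zero class in $H^1(G_{F,S},W)$ which is trivial at all places above $p$.}
\end{equation}

Choose an imaginary quadratic field $k_0$ in which $p$ splits, not contained in the field cut out by $W$ and $\epsilon$. Choose a solvable totally real $F_0/F$, disjoint from the composite of these two fields, over which $W$ is crystalline and diagonalisable at those $p$-adic places where it is not ordinary over $F$. We call these the \emph{crystalline} places. Let $K^+$ be a finite layer of the cyclotomic $\Z_p$-extension of $F_0$, and $K=k_0K^+$. Enlarge $S$ to contain the places ramified in $K/F$.

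The representation $\rho_0=1\oplus W\oplus\mu$ of $G_K$ is polarised, with $1$ paired against $\mu$; write $r_0$ for the corresponding homomorphism to $\cG_{n+2}(\cO)$. At each $v\mid p$ it has a flag along which the Hodge--Tate weights increase. This has pieces $1,W,\mu$ at a crystalline place, and is a complete flag at the other places.

\begin{theorem}\label{thm:family}
Assume \eqref{eq:assume}. If $K^+$ is large enough, there are a complete Noetherian local $\cO$-domain $\cR$, a point $x_0\colon\cR\to\cO$, and a polarised representation $\rho$ over $\cR$, unramified outside $S$ and with a stable flag at each $v\mid p$, such that:
\begin{enumerate}[(a)]
 \item $\rho$ has the multiplier of $\rho_0$, and specialises at $x_0$ to $\rho_0$ with its flags;
 \item at a crystalline place, the middle piece arises from the crystalline lifting ring with the weights of $W$;
 \item $\rho$ is absolutely irreducible over the fraction field of $\cR$.
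\end{enumerate}
\end{theorem}

\subsection{The connectedness argument}

The decomposition of $\rho_0$ gives a $G_{K^+}$-stable grading $\ad r_0=\bigoplus_{i=-2}^2\fg_i$, where
\[ \fg_0=\ad W\oplus\Ind_K^{K^+}E,\qquad \fg_1=\Ind_K^{K^+}W,\qquad \fg_2=\Hom(1,\mu). \]
The flags are preserved by $\fg_{-1}\oplus\fg_{-2}$. The line $\fg_2$ consists of self-adjoint operators. So it is a totally odd character, equal to $\epsilon^{-w}$ times a character of finite order.

\begin{lemma}\label{lem:corner}
We have $H^2(G_{K^+,S},\fg_2)=0$, and $H^1(G_{K^+,S},\fg_2)\to\bigoplus_{v\mid p}H^1(G_v,\fg_2)$ is bijective. Moreover $H^1(G_{K^+,S},\fg_{-2})\ne0$.
\end{lemma}

\begin{proof}
The character $\fg_2^\vee(1)$ has no $H^2$, by Soul\'e's theorem \cite{Sou}. It is totally even, so by the Euler characteristic formula it has no cohomology at all. By Poitou--Tate duality, $H^1$ and $H^2$ of $\fg_2$ are then the sums of the local groups at $S$. These vanish for weight reasons, except for $H^1$ above $p$. The last assertion follows from the Euler characteristic formula, since $\fg_{-2}$ is odd.
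\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Consider the ring classifying lifts of $\bar r_0$ with the given multiplier, unramified outside $S$, together with stable lifts of the flags satisfying (b). Let $\hat R$ be the completion of its localisation at the point $\rho_0$. It suffices to find a prime of $\hat R$ at which the universal representation $\rho$ is absolutely irreducible.

We write $O(1)$ for quantities bounded independently of the layer $K^+$, such as the number of places above $S$. Let $d'$ be the sum of the degrees $[K_v:\Q_p]$ over the $p$-adic places of $K^+$ which are not crystalline.

\emph{Step 1: counting equations.} By the global Euler characteristic formula, the unrestricted lifting ring has a presentation with at least $d(n+2)(n+3)/2$ more variables than equations.

The kernel of a surjection of complete local rings needs at most as many generators as the drop in embedding dimension plus the number of relations of the target. By the local Euler characteristic formula, requiring a flag to be stable therefore imposes at most $[K_v:\Q_p]\cdot\dim(\text{flag variety})+O(1)$ equations. The crystalline lifting ring is regular at $W$ \cite{Kis}, so after localisation (b) imposes at most $[K_v:\Q_p]\,n(n+1)/2+O(1)$ more.

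Hence $\hat R$ is the quotient of a regular local ring whose dimension exceeds the number of equations by at least $2d+nd'-O(1)$. Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA2} now shows that, if $\Spec\hat R=Y\cup Y'$ for closed subsets neither of which contains the other, then
\begin{equation}\label{eq:conn}
 \dim(Y\cap Y')\ge 2d+nd'-O(1).
\end{equation}

\emph{Step 2: the reducible locus.} Choose an element of $E[G_K]$ acting on $1,W,\mu$ by the scalars $-1,0,1$. By averaging, we may suppose that it is negated by the anti-involution $g\mapsto\mu(g)(g^c)^{-1}$. By Hensel's lemma, its image under $\rho$ splits $\hat R^{n+2}$ as $L_1\oplus L_2\oplus L_3$, with ranks $1,n,1$. The projectors $e_i$ lie in $\mathcal A=\hat R[\rho(G_K)]$, and $e_{4-i}$ is the adjoint of $e_i$. Let $I_{ij}$ be the ideal generated by the entries of $e_i\mathcal Ae_j$. Then $I_{12}=I_{23}$ and $I_{21}=I_{32}$. Put
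\[ Y=V(I_{21}),\qquad Y'=V(I_{12}+I_{13}). \]
By Nakayama's lemma $e_i\mathcal Ae_i=\operatorname{End}(L_i)$. So at any geometric point, a stable subspace is a sum of some of the $L_i$. If it is proper and non-zero, then either it or its orthogonal complement is a single $L_i$. If $L_1$ or $L_2$ is stable, the point lies in $Y$; and $Y'$ is the locus where $L_3$ is stable. Thus $Y\cup Y'$ contains every reducible point.

\emph{Step 3: neither set contains the other.} Let $\beta$ be a cocycle representing a non-zero class in $H^1(G_{K^+,S},\fg_{-2})$. The family $(1+t\beta)r_0$, with constant flags, is integral for small $t$, and so defines a map $\hat R\to E[[t]]$. At its generic point the trivial character is a subrepresentation but $\mu$ is not. This point lies in $Y\setminus Y'$.

By Shapiro's lemma, \eqref{eq:assume} gives a non-zero class in $H^1(G_{K^+,S},\fg_1)$ which is trivial above $p$. The group $U=\exp(\fg_1\oplus\fg_2)$ is a central extension of $\fg_1$ by $\fg_2$. By Lemma \ref{lem:corner}, the class lifts to a cocycle $u$ with values in $U$, and $u$ can be adjusted to be trivial in $H^1(G_v,U)$ for all $v\mid p$. Thus $ur_0|_{G_v}$ is conjugate to $r_0|_{G_v}$ by an element of $U$, which we use to transport the flag.

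Conjugating by the cocharacter defining the grading, we obtain a polynomial family whose value at $t=0$ is $r_0$ with its flags. At its generic point $L_3$ is stable. If $I_{21}$ also vanished there, then $L_1\oplus L_3$ would be stable, and would split the extension of $1$ by $W$. So this point lies in $Y'\setminus Y$.

\emph{Step 4: the intersection.} We bound the tangent space of the scheme $V(I_{12}+I_{13}+I_{21})$. Up to $O(1)$, it embeds in $H^1(G_{K^+,S},\fg_0\oplus\fg_2)$. We consider the three components in turn.
\begin{itemize}
 \item The $\fg_2$-component is trivial above $p$, because the flags deform. So it is zero, by Lemma \ref{lem:corner}.
 \item The group $H^1(G_{K,S},E)$ has dimension $d+O(1)$, since the Leopoldt defect is bounded in the cyclotomic tower \cite[\S X.3]{NSW}.
 \item The $\ad W$-component lies in $H^1_f$ at the crystalline places. At the other $p$-adic places it comes from $H^1(G_v,\mathfrak b)$, for a Borel subalgebra $\mathfrak b$, and $H^1_f(G_v,\mathfrak b)$ has codimension $n[K_v:\Q_p]+O(1)$ in this group. Thorne has shown that $H^1_f(K^+,\ad W)=0$ for any polarisable automorphic $W$ which is irreducible on $G_{K(\zeta_{p^\infty})}$ \cite{Tho22}. So these components span a space of dimension at most $nd'+O(1)$.
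\end{itemize}
Thus $\dim(Y\cap Y')\le d+nd'+O(1)$. For large $d$ this is incompatible with \eqref{eq:conn}, so $Y\cup Y'\ne\Spec\hat R$.
\end{proof}

\subsection{The monodromy of the family}

\begin{proposition}\label{prop:monodromy}
The representation $\rho$ of Theorem \ref{thm:family} is connected over the fraction field of $\cR$.
\end{proposition}

\begin{proof}
Work over an algebraic closure of the fraction field, and extend $x_0$ to the integral closure of $\cR$ in it. Let $H$ be the Zariski closure of $\mathbb G_m\cdot\rho(G_K)$, and $G'\subset G_K$ the preimage of $H^0$.

By Clifford's theorem, $\rho|_{G'}$ is a sum of $G_K$-conjugate irreducible representations. Specialising their traces writes $\rho_0|_{G'}$ as a sum of the same number of conjugate representations. But the trivial character occurs exactly once in $\rho_0|_{G'}$. So $H^0$ is irreducible.

Let $\gamma\in G'$ be a power of an unramified Frobenius element. The eigenvalues of $\rho(\gamma)$, suitably ordered, satisfy the monomial equations defining a maximal torus of $H^0$. Hence so do those of $\rho_0(\gamma)$. Taking logarithms of complex absolute values, we find that $\operatorname{Lie}H$ contains a conjugate of $\operatorname{diag}(0,w,\dots,w,2w)$, and therefore of $\operatorname{diag}(-1,0,\dots,0,1)$. By a theorem of Kostant \cite[Theorem 1.2]{Katz}, an irreducible semisimple Lie algebra containing this matrix is $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{so}$.

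In each case $H^0$ contains regular elements. It is its own normaliser, except in the orthogonal case with $n$ even. In that case $H\subset\mathrm{GO}_{n+2}$. The similitude character $\mu'$ satisfies $\rho\cong\rho^\vee\otimes\mu'$, so it specialises to $\mu$. The sign character $\det\rho/(\mu')^{(n+2)/2}$ then specialises to $\det W/\mu^{n/2}$, which is trivial by (iii). So $H=H^0$ here too.
\end{proof}

\section{Linking two congruent representations}\label{sec:link}

Throughout this section, $\zeta_p\notin K$ and $N$ is even. We fix two large polarised representations $r_1,r_2\colon G_{K^+}\to\cG_N(\cO)$ with multiplier $\epsilon^{1-N}$ and the same reduction $\bar r$. We also fix a finite set $S=S_p\sqcup S'$ of places of $K^+$ outside which they are unramified, $S_p$ being the set of $p$-adic places.

\subsection{An approximate family}

Let $A_0=\cO\times_k\cO$, and let $A=A_0[[T]]$, with maximal ideal $\fm$. Put $z=\varpi+T$ and $A_e=A/T\fm^e$. The pair $(r_1,r_2)$ takes values in $\cG_N(A_0)$. Let $\Gamma_0$ be the image of $(r_1,r_2,\epsilon)$. It acts by conjugation on the finite $p$-group $H_e=1+TM_N(A_e)$, giving a homomorphism $H_e\rtimes\Gamma_0\to\cG_N(A_e)$.

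We choose constants, depending only on $\Gamma_0$, in the following order.
\begin{itemize}
 \item By irreducibility, there are $s_0$ elements of $G_{K(\zeta_{p^\infty})}$ whose images span an $A_0$-module containing $\varpi^aM_N(A_0)$, for some $a\ge1$. Put $s=s_0+N^2+1$ and $C=3a$.
 \item Choose $b\ge2$ so that every coset of $1+TM_N(k[[T]])$ in $\GL_N(k[[T]])$ has the following two properties. The proportion of its elements whose discriminant is divisible by $T^b$ is less than $1/(2s^2)$. For each $q\in\FF_p^\times\setminus\{1\}$, it contains a matrix $\Phi$ with $\det(\operatorname{Ad}\Phi-q)\not\equiv0\bmod T^b$. This is possible because the zero set of a non-zero polynomial has measure zero.
 \item Choose $e>2C+b$.
\end{itemize}

\begin{proposition}\label{prop:embed}
After a solvable base change, which may be taken to have arbitrarily large completions at $S$, the map to $\Gamma_0$ lifts to a surjection $G_{K^+}\to H_e\rtimes\Gamma_0$ which is unramified outside $S$ and sends the decomposition groups at $S$ into $\Gamma_0$.
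\end{proposition}

\begin{proof}
Choose an open normal subgroup $\Gamma_1\subset\Gamma_0$ which acts trivially on $H_e$ and lies in the Frattini subgroup of $H_e\rtimes\Gamma_0$. Over a number field, every split embedding problem with finite nilpotent kernel has a surjective solution, by a theorem of Shafarevich \cite[\S IX.6]{NSW}. So there is a surjection $G_{K^+}\to H_e\rtimes(\Gamma_0/\Gamma_1)$ lifting the given map. It induces a homomorphism to $H_e\rtimes\Gamma_0$, which is surjective by the choice of $\Gamma_1$. Now make a base change which preserves this surjectivity, and which trivialises the map to $H_e\rtimes(\Gamma_0/\Gamma_1)$ locally at $S$ and at all the places where it ramifies.
\end{proof}

We make such a base change; note that still $\zeta_p\notin K$. We take it large enough that $K/K^+$ is unramified at all finite places, $d$ is even, and the places of $S$ split in $K$. We also arrange that $\bar r$ is trivial at $S$, that $r_1,r_2$ are unipotently ramified at $S'$, that $q_v\equiv1\bmod p^N$ for $v\in S'$, and that $[K_v:\Q_p]>N(N+1)/2+1$ for $v\in S_p$.

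Let $r_A\colon G_{K^+,S}\to\cG_N(A_e)$ be the resulting representation, and $\rho_A$ its restriction to $G_K$. Choose a split place $v_a\notin S$ with $q_{v_a}\not\equiv1\bmod p$, such that $\det(\operatorname{Ad}\rho_A(\mathrm{Fr}_{v_a})-q_{v_a})$ is non-zero in $k[T]/T^b$.

\subsection{Taylor--Wiles elements}

Let $G_\infty$ be the image of $G_{K(\zeta_{p^\infty})}$ in $G_{K^+,S}$. Let $\Omega\subset G_\infty$ be the open set on which the discriminant of $\rho_A$ is non-zero in $k[T]/T^b$. Its complement has measure less than $1/(2s^2)$. The next lemma is a quantitative form of Carayol's observation that a deformation of an irreducible representation is determined by its trace.

\begin{lemma}\label{lem:TW}
There are elements $\sigma_1,\dots,\sigma_l\in\Omega$, regular for both $r_1$ and $r_2$, with the following property. If $J$ is a finite $A_e$-module and $\kappa\in Z^1(G_{K^+,S},\ad r_A(1)\otimes J)$ satisfies $\tr(\kappa(\sigma_i)\rho_A(\sigma_i))=0$ for all $i$, then $z^C\kappa$ is a coboundary.
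\end{lemma}

\begin{proof}
The cocycles with coefficients in the Pontryagin dual of $A_e$ form an Artinian module, and every $J$ embeds in a power of this dual. So there are finitely many $\sigma_i$ for which the hypothesis forces $\tr(\kappa(\sigma)\rho_A(\sigma))=0$ for all $\sigma\in\Omega$ which are regular for $r_1$ and $r_2$. By density, this then holds on all of $\Omega$.

Write $\rho=\rho_A$ and $\delta=z^a$. Extend $\partial(g)=\kappa(g)\rho(g)$ linearly to $A_e[G_\infty]$, so that $\partial(xy)=\partial(x)\rho(y)+\rho(x)\partial(y)$. Since $\rho(G_\infty)$ contains $H_e$, there are $g_1,\dots,g_s\in G_\infty$ and linear combinations $u_{ij}$ of them with $\rho(u_{ij})=\delta E_{ij}$, where $E_{ij}$ are the matrix units.

Suppose that $x\in\ker\rho$ is supported on at most $2s$ group elements. By the measure estimate, there is $g'\in G_\infty$ such that every $xg_ig'$ is supported on $\Omega$. Then $\tr(\partial(x)\rho(g_i)\rho(g'))=0$ for all $i$, so $\delta\,\partial(x)=0$.

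Apply this to $x=gu_{i1}-\sum_j\rho(g)_{ji}u_{j1}$, multiply on the right by $E_{1i}$, and sum over $i$. With $X=\delta\sum_i\partial(u_{i1})E_{1i}$, we obtain
\[ \delta^2\partial(g)=X\rho(g)-\rho(g)X\qquad(g\in G_\infty). \]
So $\delta^2\kappa$ is cohomologous to a cocycle vanishing on $G_\infty$. The values of that cocycle commute with the $\delta E_{ij}$, so they become scalar on multiplication by $\delta$. Thus the class of $\delta^3\kappa$ comes from the cohomology of the abelian group $\Gal(K(\zeta_{p^\infty})/K^+)$ with values in the scalar matrices. As $\zeta_p\notin K$, some element of this group acts on them by a scalar which is not $1$ modulo $\fm$. Hence that cohomology vanishes.
\end{proof}

\subsection{The patched lifting ring}

For a finite set of places $Q$, let $G_Q$ be the Galois group over $K^+$ of the maximal pro-$p$ extension of $K(\bar r,\zeta_p)$ unramified outside $S\cup\{v_a\}\cup Q$. For each $m\ge1$, choose a set $Q_m$ of $l$ new split places, with $q_v\equiv1\bmod p^m$, whose Frobenius elements tend to $\sigma_1,\dots,\sigma_l$ as $m\to\infty$. Fix a non-principal ultrafilter on the set of $m$. Limits, and the words ``almost all $m$'', refer to it.

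Let $\mathcal F$ be the free profinite product of the groups $G_v$, for $v\in S\cup\{v_a\}$, and a free group of large finite rank. Fix a surjection $\mathcal F\to G_\emptyset$ which is the natural map on each $G_v$. By Burnside's basis theorem, $G_{Q_m}$ is generated by lifts of generators of $G_\emptyset$ and a bounded number of inertia elements. So we can arrange that this surjection lifts to a surjection $\mathcal F\to G_{Q_m}$, again natural on each $G_v$, for every $m$.

Let $\Gamma$ be the quotient of $\mathcal F$ whose finite quotients are those which factor through $G_{Q_m}$ for almost all $m$. It surjects onto $G_\emptyset$. Let $\phi_i,\tau_i\in\Gamma$ be the limits of a Frobenius element and of a generator of inertia at the $i$-th place of $Q_m$. These two elements commute.

\begin{definition}
Let $R_\infty$ be the complete local $\cO$-algebra classifying the following data:
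\begin{itemize}
 \item a lift $r$ of $\bar r$ to $\Gamma$, with multiplier $\epsilon^{1-N}$, trivial on inertia at $v_a$;
 \item for $v\in S$, a matrix $\alpha_v$ lifting the identity;
 \item polynomials $P_1,\dots,P_l$ of degree less than $N$, with coefficients in the maximal ideal, such that $\rho(\tau_i)=1+P_i(\rho(\phi_i))$.
\end{itemize}
The representations $\alpha_v^{-1}\rho|_{G_v}\alpha_v$ make it an algebra over $\Rloc=\widehat\bigotimes_{v\in S}R_v^\square$.
\end{definition}

Taking $\alpha_v=1$ and $P_i=0$, the representation $r_A$ gives a map $R_\infty\to A_e$. Setting $T=0$ gives two $\cO$-points $y_1,y_2$, whose restrictions to $\Rloc$ we call $b_1,b_2$. By Proposition \ref{prop:embed}, the map $\Rloc\to A_e$ is the constant family $(b_1,b_2)$.

Write $R_\infty=\Rloc[[x_1,\dots,x_h]]/I$. Let $f$ be a column vector of generators of $I$, and $\Jac$ its Jacobian matrix with respect to $x$. Put
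\[ n_0=N^2+Nl-dN(N-1)/2 . \]

\begin{lemma}\label{lem:obstruction}
\leavevmode
\begin{enumerate}[(a)]
 \item For every finite $A_e$-module $J$, the cokernel of $\Jac\colon J^h\to\Hom(I,J)$ is killed by $z^C$.
 \item The matrix $\Jac$ has rank $h-n_0$ at $y_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=\ad r_A\otimes J$, and take $m$ large. Consider the Selmer group in $H^1(G_{K^+,S\cup Q_m},M)$ of classes which are trivial at $S$, and whose value on inertia at each place of $Q_m$ is a polynomial in $\rho_A(\mathrm{Fr})$ with coefficients in $J$. The local condition at $Q_m$ contains the unramified classes, and the classes sending a generator of inertia into $J\cdot\rho_A(\mathrm{Fr})$. So a dual Selmer class is unramified at $Q_m$ and satisfies the hypothesis of Lemma \ref{lem:TW}. Hence $z^C$ kills the dual Selmer group.

(a) By the Artin--Rees lemma, $\theta\in\Hom(I,J)$ defines a square-zero extension $B'\to B$ of finite $\Rloc$-algebras with kernel $J$, where $B$ is a quotient of $R_\infty$. The element $\theta$ is in the image of $\Jac$ exactly when $R_\infty\to B$ lifts to $B'$ over $\Rloc$. There are only finitely many continuous homomorphisms $\mathcal F\to\cG_N(B')$, so it is enough to solve this lifting problem for $G_{Q_m}$, for almost all $m$.

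At $S$ the local lifts are prescribed up to conjugacy. At a place of $Q_m$ we may lift the Frobenius matrix and the polynomial arbitrarily. The two resulting matrices commute, and so they satisfy the tame relation once $m$ is large. The obstruction to a global lift therefore lies in the compactly supported $H^2$ of $M$, modulo the image of the local conditions. By Poitou--Tate duality, this group is the Pontryagin dual of the dual Selmer group. The obstruction is functorial in $J$, so it vanishes for $z^C\theta$.

(b) Take $J=\cO/\varpi^j$, viewed as an $A_e$-module through $y_2$. The kernel of $\Jac$ on $J^h$ consists of Selmer cocycles, together with choices of trivialisations at $S$ and of polynomials at $Q_m$. We compute its length by the Greenberg--Wiles formula. The trivialisations cancel the local terms at $S$. Coboundaries, together with the global $H^0$, contribute $jN^2$. Each place of $Q_m$, together with its polynomial, contributes $jN$, and each real place contributes $-jN(N-1)/2$. The remaining terms are the dual Selmer group and $H^0(K^+,M^\vee(1))$. They have bounded exponent and a bounded number of generators. So the length is $jn_0+O(1)$ as $j\to\infty$.
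\end{proof}

\subsection{Newton's method}

\begin{definition}
A prime of $R_\infty$ is \emph{smooth} if, locally at it, $I$ is generated by $h-n_0$ elements whose Jacobian has rank $h-n_0$. It is \emph{good} if, in addition, $\rho$ is absolutely irreducible there, each $\phi_i$ is regular, and no two eigenvalues of $\rho(\mathrm{Fr}_{v_a})$ have ratio $q_{v_a}$. Both conditions are open.
\end{definition}

\begin{theorem}\label{thm:link}
The point $y_2$ is smooth. There are a good prime $\fp$, lying over the maximal ideal of $\Rloc$, and primes $\fl_1,\fl_2$ of $R_\infty$, such that $\fl_i$ contains $\ker b_i$ and specialises to both $y_i$ and $\fp$. Moreover, the $N!$-th powers in the image of $\rho$ act absolutely irreducibly at $\fp$.
\end{theorem}

\begin{proof}
Let $x^0\in\fm^{\oplus h}$ lift the point $R_\infty\to A_e$, so that $f(x^0)\in T\fm^e$. Let $\mathsf Y$ be a matrix whose rows generate the relations among the entries of $f$; thus $\mathsf Yf=0$. Apply Lemma \ref{lem:obstruction}(a) to the tautological homomorphism from $I$ to $J=I\otimes A/\fm^e$. We obtain constant matrices $\mathsf G,\mathsf G'$ over $A$ with
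\begin{equation}\label{eq:newton}
 z^C=\Jac(x)\,\mathsf G+\mathsf G'\,\mathsf Y(x)+\mathsf E(x),\qquad \mathsf E(x^0)\equiv0\bmod\fm^e .
\end{equation}

We now pass to a chart of the blow-up, on which $\fm$ becomes principal. Let $A'$ be the $z$-adic completion of $\cO[z,u]/(\varpi-z(1-u))$. It is regular, and $A'/z=k[u]$, so it is a domain. The two projections $A\to\cO[[T]]$, followed by $T\mapsto zu$, give two maps $A\to A'$. Both send $z$ to $z$ and $\fm$ into $zA'$. For each of them, iterate
\[ x\longmapsto x'=x-z^{-C}\,\mathsf Gf(x), \]
starting from $x^0$. By \eqref{eq:newton}, $f(x')$ is equal to $z^{-C}\mathsf E(x)f(x)$ plus terms which are at least quadratic in $z^{-C}f(x)$. Suppose that $x\equiv x^0\bmod z^{e-C}$ and that $f(x)\in uz^jA'$ with $j\ge e$. Since $e>2C$, it follows that $f(x')\in uz^{j+1}A'$. So the iteration converges to a zero of $f$ congruent to $x^0$ modulo $uz^{e-C}$.

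We have thus constructed two maps $R_\infty\to A'$. Let $\fl_1,\fl_2$ be their kernels. At $u=0$ they give the points $y_1,y_2$. At $u=1$ they give one and the same point with values in $k[[T]]$, because the two maps $A\to k[[T]]$ agree. Let $\fp$ be its kernel.

The representation at $\fp$ is congruent to $r_A$ modulo $T^b$. So the conditions on $\phi_i$ and $\mathrm{Fr}_{v_a}$ hold there. For each idempotent $X\in M_N(k)$, its image contains a matrix congruent to $1+TX$ modulo $T^2$. The $N!$-th power of this matrix, minus $1$, has leading coefficient a non-zero multiple of $X$. As idempotents span $M_N(k)$, the $N!$-th powers act absolutely irreducibly.

It remains to prove smoothness. Along either solution, $z^C-\mathsf E$ is invertible over $A'[1/z]$, and $\mathsf Y\Jac=0$. So \eqref{eq:newton} shows that the image of $\Jac$ equals the kernel of $\mathsf Y$ at every point of $\Spec A'[1/z]$. The dimension of this kernel is the minimal number of local generators of $I$. The ranks of $\Jac$ and $\mathsf Y$ are lower semicontinuous with constant sum, so they are constant. By Lemma \ref{lem:obstruction}(b), the rank of $\Jac$ is $h-n_0$.
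\end{proof}

The conclusions persist on enlarging $\cO$: choose a prime above $\fp$, and lift the $\fl_i$ by going-down.

\begin{lemma}\label{lem:components}
Let $B$ be a complete Noetherian local $\Rloc$-algebra with residue field $k$, and $R_B=B\hat\otimes_{\Rloc}R_\infty$. Let $y$ be a prime of $R_B$ lying over a smooth prime of $R_\infty$, and over the prime $\mathfrak b$ of $B$.
\begin{enumerate}[(a)]
 \item The map $B\to R_{B,y}$ is flat. Each component of $\Spec R_B$ through $y$ dominates a component of $\Spec B$, and exceeds it in dimension by $n_0$.
 \item Every minimal prime of $R_{B,y}$ is contained in $\mathfrak bR_{B,y}$.
 \item If $\mathfrak b$ is maximal, each geometrically irreducible component of $\Spec B$ is dominated by exactly one component through $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $B\to B[[x]]$ is flat with geometrically regular fibres. By the Jacobian condition, the local generators of $I$ form part of a regular system of parameters in these fibres. So $B\to R_{B,y}$ is also flat with geometrically regular fibres, and (a) follows.

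The fibre over $\mathfrak b$ is a domain. So an element outside $\mathfrak bR_{B,y}$ is not a zero-divisor, by the local criterion of flatness. This gives (b).

For (c), let $B'$ be the normalisation of the component. It is local with residue field $k$. Then $B'\otimes_BR_{B,y}$ is local and normal, hence a domain.
\end{proof}

\section{Automorphic forms and patching}\label{sec:patch}

We keep the notation of the previous section. Fix a shape at each $v\in S_p$, and let $\lambda$ be the dominant weight corresponding to their Hodge--Tate weights. Put $\Lambda=\widehat\bigotimes\Lambda_v$. The symbol $\chi$ stands either for $1$, or for a choice of $N$ distinct characters at each $v\in S'$. Put
\[ B^\chi=\widehat\bigotimes_{v\in S_p}R_v\ \hat\otimes\ \widehat\bigotimes_{v\in S'}R_v^\chi,\qquad R^\chi=B^\chi\hat\otimes_{\Rloc}R_\infty . \]
We take $\cO$ so large that the components of the local rings are geometrically irreducible. A product of components of generic characteristic $0$ is then geometrically irreducible \cite[Lemma 3.3]{BLGHT}.

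\subsection{Hida theory}

Let $G$ be the unitary group in $N$ variables for $K/K^+$ which is compact at infinity and quasi-split at all finite places. For $Q=Q_m$ or $\emptyset$, we consider algebraic modular forms on $G$ of weight $\lambda$, with coefficients in $E/\cO$, at the following levels:
\begin{itemize}
 \item at $v\in S_p$, the matrices which are block upper triangular, with $1\times1$ blocks equal to $1$, modulo a varying power of $p$;
 \item at $v\in S'$, the Iwahori subgroup with character $\chi$, and at $v_a$, the Iwahori subgroup;
 \item at $v\in Q_m$, the kernel of the natural map from the Iwahori subgroup onto $(\Z/p^m)^N$;
 \item hyperspecial subgroups elsewhere.
\end{itemize}
The Iwahori subgroup at $v_a$ has no $p$-torsion, so all stabilisers have order prime to $p$. Take the ordinary part for the parabolic subgroups given by the shapes, pass to the limit over the level at $p$, and localise at the maximal ideal defined by $\bar r$. Let $M_Q^\chi$ be the largest quotient of the Pontryagin dual on which the diamond operators at $p$ act through $\Lambda$. Put $\Delta_{Q_m}=(\Z/p^m)^{Nl}$ and $\Delta_\emptyset=1$. Let $\TT_Q^\chi$ be the algebra of endomorphisms of $M_Q^\chi$ generated by $\Lambda[\Delta_Q]$ and the unramified Hecke operators at split places. We need the following standard facts.
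\begin{enumerate}[(H1)]
 \item $M_Q^\chi$ is finite free over $\Lambda[\Delta_Q]$, and its $\Delta_Q$-coinvariants correspond to Iwahori level at $Q$. Its specialisation at a finite-order point of $\Lambda$ is dual to a space of classical forms of weight $\lambda$. If all the shapes are ordinary, the same holds at every arithmetic point of dominant weight.
 \item $M_Q^\chi/\varpi$ is independent of $\chi$, compatibly with the Hecke operators.
 \item A classical eigenform has a conjugate self-dual Galois representation, satisfying local--global compatibility up to semisimplification at split places away from $p$. If this representation is irreducible, it is automorphic and has the given shapes.
 \item Conversely, an automorphic lift of $\bar r$ gives a classical point of $\TT_\emptyset^1$ if it is unramified outside $S$, unipotently ramified at $S'$, and its automorphic representation has an ordinary vector of the relevant weight and level at $p$.
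\end{enumerate}
For ordinary shapes these are in \cite[\S2]{Ger}, with base change and descent from \cite{Lab}. The proof of (H1) uses only the condition on stabilisers and the fact that the $U_p$-operator lowers the level, so it applies to any parabolic subgroup; compare \cite[\S3]{Hev}. The assertion about shapes in (H3) is \cite[Theorem 1.7]{Hev}.

By (H1), an element of $\TT_Q^\chi$ which vanishes at all classical points of weight $\lambda$ is zero. So $\TT_Q^\chi$ carries a determinant of $G_K$, in the sense of \cite{Che}. Let $\cP$ be the completed tensor product of $\Lambda$ with the deformation ring of the residual determinant, viewed on the index $2$ subgroup of $\mathcal F$ fixing $K$. This ring is Noetherian. It maps to $R^\chi$, and $\cP[\Delta_Q]$ surjects onto $\TT_Q^\chi$.

\subsection{A lemma on supports}

We have no bound on the rank of $M_{Q_m}^\chi$ as $m$ varies. The following lemma replaces the usual argument with depth.

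\begin{lemma}\label{lem:support}
Let $P$ be a complete regular local ring. Let $F_\bullet$ be a chain complex in degrees $0,\dots,g$ whose terms are completions of free $P$-modules, and put $M=H_0(F_\bullet)$. Let $\mathfrak a$ be an ideal whose elements act null-homotopically on $F_\bullet$. Suppose that $y$ is a prime with $M_y\ne0$, and that $\mathfrak aP_y$ has height at least $g$. Then $M$ has a finitely generated quotient whose support contains a prime $\mathfrak q\subset y$ of height $g$.
\end{lemma}

\begin{proof}
Choose $f_1,\dots,f_g\in\mathfrak a$ forming a regular sequence in $P_y$, and null-homotopies $h_j$ for them. Put $F^{(j)}=F_\bullet/(f_1,\dots,f_j)$. Then $h_j$ induces a map $H_{j-1}(F^{(j-1)})\to H_j(F^{(j)})$. After localising at $y$, this has a left inverse, namely the connecting map of
\[ 0\to F^{(j-1)}\xrightarrow{f_j}F^{(j-1)}\to F^{(j)}\to0 . \]
So the composite $M\to H_g(F^{(g)})\subset F_g^{(g)}$ is injective at $y$, and some element of its image is non-zero at $y$.

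The module $F_g^{(g)}$ embeds in a product of copies of $P/(f_1,\dots,f_g)$. The coordinates of our element generate a finitely generated ideal with the same annihilator, so one of them is non-zero at $y$. Thus $M$ has a quotient which is an ideal of $P/(f_1,\dots,f_g)$, and is non-zero at $y$. Every associated prime of $P_y/(f_1,\dots,f_g)$ has height $g$, which proves the lemma.
\end{proof}

\subsection{The patched support}

Let $\Delta=\Z_p^{Nl}$, and choose a surjection of $\Lambda[[\Delta]]$-algebras $P=\Lambda[[\Delta]][[X_1,\dots,X_g]]\to\cP[[\Delta]]$. By (H1), the Koszul complex of the operators $X_i\otimes1-1\otimes X_i$ is a free resolution of $M_{Q_m}^\chi$ of length $g$ over $\Lambda[\Delta_{Q_m}][[X_1,\dots,X_g]]$. Reduce these complexes modulo $\fm_P^j$, take their ultraproduct over $m$, and pass to the inverse limit over $j$. An ultraproduct of free modules over a finite local ring is free. So we obtain a complex $F_\bullet$ as in Lemma \ref{lem:support}. Put $M_\infty^\chi=H_0(F_\bullet)$.

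Let $\mathfrak a_m$ be the kernel of $P\to\TT^\chi_{Q_m}$, and let $\mathfrak a$ be the ideal of limits of sequences $f_m\in\mathfrak a_m$. Each $f_m$ is null-homotopic on the $m$-th resolution. Hence the elements of $\mathfrak a$ are null-homotopic on $F_\bullet$.

\begin{definition}
Let $Z^\chi\subset\Spec\cP$ be the image of the union of the supports of the finitely generated quotients of $M_\infty^\chi$. We say that a prime of $R^\chi$ \emph{lies in $Z^\chi$} if its image in $\Spec\cP$ does.
\end{definition}

\begin{proposition}\label{prop:Z}
\leavevmode
\begin{enumerate}[(a)]
 \item $Z^\chi$ is stable under specialisation, and its points of characteristic $p$ do not depend on $\chi$.
 \item Every classical $\cO$-point of $\TT_\emptyset^1$ lies in $Z^1$.
 \item Let $y$ be a good prime of $R^\chi$ lying in $Z^\chi$. Suppose that all components of $\Spec B^\chi$ through its image have the expected dimension $\dim\Lambda+N^2|S|+dN(N-1)/2$. Then some component of $\Spec R^\chi$ through $y$ lies in $Z^\chi$.
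 \item Suppose that $f_m\in\cP$ tend to an element which is non-zero at some point of $Z^1$. Then $f_m$ has non-zero image in $\TT^1_{Q_m}$ for almost all $m$.
 \item If an $\cO$-point of $R^1$ above $y_1$ lies in $Z^1$, then it defines a point of $\TT^1_\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from the definition and (H2). Part (d) holds because $\mathfrak a$ kills $M_\infty^1$. For (b), an eigenform gives surjections $M^1_{Q_m}\to\cO$ for all $m$, and hence a surjection $M^1_\infty\to\cO$.

(c) Let $\cP_\Gamma$ be the quotient of $\cP$ over which the determinant factors through $\Gamma$ and is conjugate self-dual. Inside the absolutely irreducible locus of $\Spec\cP_\Gamma$, let $X$ be the closed subset where the local conditions defining $B^\chi$ hold.

We claim that the irreducible points in the image of $V(\mathfrak a)$ lie in $X$. Indeed, each equation defining $\cP_\Gamma$ is a limit of elements of $\mathfrak a_m$. The points of $\Spec\cP$ which are either reducible or satisfy the local conditions form a closed set, independent of $m$. By (H3) it contains every classical point, so its ideal lies in every $\mathfrak a_m$. This proves the claim. Moreover, $V(\mathfrak a)$ is finite over $\Spec\cP$, since by (H3) the generators of $\Delta$ are roots of the characteristic polynomials of the $\tau_i$.

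Next we compare $X$ with $\Spec R^\chi$. The Cayley--Hamilton algebra over $\cP_\Gamma$ is a finite module \cite[Proposition 3.6]{WE}, and is an Azumaya algebra on the irreducible locus \cite[Corollary 2.23]{Che}. So the data $(r,\alpha_v,P_i)$ with the universal determinant, and no condition on their reduction, are parametrised by a scheme of finite type over $\cP_\Gamma$. Its completion at a closed point is $\Lambda\hat\otimes R_\infty$. Near a good point:
\begin{itemize}
 \item the choices of $\rho$ form a $\mathrm{PGL}_N$-torsor, and the polarisations form a $\mathbb G_m$-torsor;
 \item the $P_i$ exist and are unique, because $\tau_i$ commutes with the regular element $\phi_i$;
 \item triviality of inertia at $v_a$ is automatic, by the tame relation and Nakayama's lemma.
\end{itemize}
So this scheme is smooth of relative dimension $N^2(|S|+1)$ there. Near $y$, the set $\Spec R^\chi$ is the preimage of $X$. By going-down, each component of $X$ through the image of $y$ is dominated by a component of $\Spec R^\chi$ through $y$. By Lemma \ref{lem:components}(a) and the dimension formula, its closure has dimension
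\[ \dim\Lambda+N^2|S|+dN(N-1)/2+n_0-N^2(|S|+1)=\dim\Lambda+Nl=\dim P-g . \]
Thus Lemma \ref{lem:support} applies at a prime of $P$ above the image of $y$. It gives a point of $Z^\chi$ of dimension $\dim P-g$ which specialises to the image of $y$. This must be the generic point of one of these components.

(e) The elements $\tau_i$ act trivially at $y_1$, so the only point of $V(\mathfrak a)$ above our point is the one where $\Delta$ is trivial. Hence $M^1_\infty$ surjects onto $\cO$, with $P$ acting through that point. Fix $j$. For almost all $m$, there is then an ordinary eigenform of Iwahori level at $Q_m$, with the eigenvalues of $y_1$, generating a module isomorphic to $\cO/\varpi^j$.

Let $v\in Q_m$. Since $q_v\equiv1\bmod\varpi^j$, the Iwahori--Hecke algebra at $v$ acts through the group ring of $\Z^N\rtimes\mathfrak S_N$. Write $U_1,\dots,U_N$ for the generators of $\Z^N$. The element $\mathrm{Tr}=\sum_{\omega\in\mathfrak S_N}\omega$ is the trace to hyperspecial level. Write $\prod_{i<i'}(U_i\otimes1-1\otimes U_{i'})=\sum_\iota a_\iota\otimes a'_\iota$. Then $\sum_\iota a_\iota\,\omega(a'_\iota)=0$ for $\omega\ne1$, and so
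\[ \sum_\iota a_\iota\cdot\mathrm{Tr}\cdot a'_\iota=\prod_{i<i'}(U_i-U_{i'}); \]
compare \cite[\S3]{NT}. By (H3), the square of the right-hand side acts on our eigenform as the discriminant of $r_1(\mathrm{Fr}_v)$. This has bounded valuation, since the $\sigma_i$ are regular for $r_1$.

Applying a suitable $\mathrm{Tr}\cdot a'_\iota$ at each of the $l$ places, we obtain an eigenform of hyperspecial level at $Q_m$ generating a module of length $j-O(1)$. As $j$ is arbitrary, our point lies in the support of $M^1_\emptyset$.
\end{proof}

\section{Auxiliary automorphic representations}

\subsection{Ordinary lifts with prescribed monodromy}

\begin{theorem}\label{thm:ordinary}
Suppose that $\zeta_p\notin K$ and that $N$ is even. Let $\Pi_0$ be an $N$-dimensional large representation of $G_K$, attached to an ordinary regular algebraic, conjugate self-dual, cuspidal representation. Suppose given an integer $m_0$, and for each $v\nmid p$ of $K^+$ a nilpotent conjugacy class, which is zero for all but finitely many $v$. Then, after a solvable base change with $\zeta_p\notin K$, there is an ordinary automorphic representation $\Pi$ of $G_K$ such that:
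\begin{enumerate}[(a)]
 \item $\Pi$ and $\Pi_0$ have the same semisimplified reduction;
 \item the monodromy operator of $\Pi$ at each $v\nmid p$ lies in the given class;
 \item consecutive Hodge--Tate weights of $\Pi$ differ by at least $m_0$;
 \item the image of $\Pi$ is Zariski dense in $\GL_N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply \S\ref{sec:link} with $r_1=r_2=\Pi_0$, and with $S'$ containing the places where the given class is non-zero. Use the ordinary shapes with the weights of $\Pi_0$. The point $y_2$ extends to $R^1$, and with it so do $\fl_2$ and $\fp$. It is good, by purity at $v_a$, and it lies in $Z^1$.

By Proposition \ref{prop:Z}(c), a component through $y_2$ lies in $Z^1$. By Lemma \ref{lem:components}(b), this component contains $\fl_2$, and hence $\fp$. So $\fp$ lies in $Z^\chi$, for $\chi$ a choice of distinct characters. Now $\Spec B^\chi$ is geometrically irreducible, so only one component of $\Spec R^\chi$ passes through $\fp$, by Lemma \ref{lem:components}(c). It lies in $Z^\chi$, by Proposition \ref{prop:Z}(c). Hence every generisation of $\fp$ in $\Spec R^1/\varpi$ lies in $Z^1$.

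For $v\in S'$, the lifts whose monodromy lies in the given class form a non-empty locus of dimension $N^2$ in the generic fibre. So some component of $\Spec R_v^1$ has generic monodromy in this class. Let $\cC$ be the component of $\Spec R^1$ through $\fp$ lying over these components. Let $\zeta$ be a generic point of its special fibre which specialises to $\fp$. Then $\zeta$ is good and lies in $Z^1$. By flatness, it maps to a generic point of each $\Spec R_v^1/\varpi$. So by Proposition \ref{prop:local}(a) and Lemma \ref{lem:components}(c), $\cC$ is the only component through $\zeta$. Proposition \ref{prop:Z}(c) shows that the generic point $\xi$ of $\cC$ lies in $Z^1$.

Consider the irreducible points of $\Spec\cP$ satisfying the local conditions at $S$. The following properties hold on a neighbourhood of the image of $\xi$ in this set:
\begin{itemize}
 \item the characteristic is $0$, and the $N!$-th powers act absolutely irreducibly;
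 \item no two eigenvalues of $\mathrm{Fr}_{v_a}$ have ratio $q_{v_a}$;
 \item the monodromy at each $v\in S'$ lies in the given class.
\end{itemize}
The first two are open conditions. The third is constructible, and holds at every generisation of the image of $\xi$. Indeed, framed rings are flat over the irreducible locus, so such a generisation gives a generisation of the image of $\xi$ in $\Spec R_v^1$, which is already a generic point.

Choose $f\in\cP$, non-zero at $\xi$, whose non-vanishing implies irreducibility and, given the local conditions, these properties. Let $f_m$ be the product of $f$ with $\prod_{i\ne j}(\beta_i-q_v\beta_j)$ for all $v\in Q_m$, where $\beta_i$ are the eigenvalues of the chosen Frobenius element at $v$. The limit of the $f_m$ is non-zero at $\xi$, because the $\phi_i$ are regular there. So $f_m\ne0$ in $\TT^1_{Q_m}$ for some $m$.

Choose an arithmetic point of $\Lambda$ with weights satisfying (c), and such that at some $v\mid p$ the $N$ vectors of labelled Hodge--Tate weights are linearly independent. This is possible since $[K_v:\Q_p]\ge N$. Its finite-order twists are Zariski dense in $\Spec\Lambda$. So $f_m$ is non-zero at a classical point of this weight, and we let $\Pi$ be the associated representation. It satisfies (a) and (c). It satisfies (b), since the conditions on eigenvalues force the monodromy to vanish at $v_a$ and $Q_m$.

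Finally, by the independence of the weights, the monodromy group of $\Pi$ contains a maximal torus of $\GL_N$. Its identity component is therefore a Levi subgroup, and contains all $N!$-th powers. These act irreducibly, which gives (d).
\end{proof}

\subsection{Tensor products with induced representations}

Let $K_1/K$ be a cyclic CM extension of degree $N$, disjoint from $K(\zeta_{p^\infty})$, in which the $p$-adic places split completely. Number the places above each of them in cyclic order. We call an algebraic character $\theta$ of $G_{K_1}$ \emph{increasing} if, for some $p$-adic embedding of $K$, its Hodge--Tate weights at the $N$ extensions of this embedding strictly increase.

\begin{lemma}\label{lem:tensor}
If $\rho$ is connected and $\theta$ is increasing, then $\rho\otimes\Ind\theta$ is large.
\end{lemma}

\begin{proof}
Let $D$ be a subgroup of $\Gal(K_1/K)$. For a coset $gD$, put $\theta_{gD}=\prod_{g'\in gD}\theta^{g'}$. These characters have the same motivic weight, and different Hodge--Tate weights since $\theta$ is increasing. So their ratios have infinite order on $G_{K_1(\zeta_{p^\infty})}$. Taking $D$ trivial and comparing determinants, we see that the $\rho\otimes\theta^g$ are pairwise non-isomorphic on this group. This gives irreducibility.

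Let $\mathsf T$ be the identity component of the Zariski closure of $(\Ind\theta)(G_{K(\zeta_{p^\infty})})$. The $\theta_{gD}$ define distinct characters of this torus. Let $H$ be the projective monodromy group of $\rho$, which is connected and semisimple. By Goursat's lemma, the Zariski closure of the image of a neighbourhood of $\sigma\in G_{K(\zeta_{p^\infty})}$ contains $H\times\sigma\mathsf T$. If $\sigma$ generates $D$, then $\sigma t$ has characteristic polynomial $\prod_{gD}(X^{|D|}-c_{gD}\,\theta_{gD}(t))$, with non-zero constants $c_{gD}$. This has distinct roots for generic $t\in\mathsf T$. For such $t$ and a generic element of $H$, the tensor product is regular.
\end{proof}

\section{Proof of the main theorems}

\begin{theorem}\label{thm:sha}
For $W$ as in \S\ref{sec:reducible}, the assumption \eqref{eq:assume} is false.
\end{theorem}

To prove this, assume \eqref{eq:assume}, and let $K$, $\cR$, $\rho$ and $x_0$ be as in Theorem \ref{thm:family}.

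\subsection{The reducible point is not automorphic}

Consider data of the following kind. First, a finite CM extension $K'/K$, with places $S$ and $v_a$ satisfying the conditions imposed on the level in \S\ref{sec:patch}. Secondly, a polarised representation
\[ \eta=\sigma\otimes\psi\otimes\Ind\theta \]
of $G_{K'}$, where $\psi$ and $\theta$ are algebraic characters, and $\sigma$ is trivial or attached to a newform over $\Q$. We require that $\rho\otimes\eta$ has multiplier $\epsilon^{1-\dim(\rho\otimes\eta)}$, and that $\eta$ is ordinary, with consecutive Hodge--Tate weights differing by at least $w+2$. There are countably many such data.

Filter $\rho\otimes\eta$ at each $v\mid p$, first by the flag of $\eta$ and then by that of $\rho$. The Hodge--Tate weights of the pieces at $x_0$ increase, so they define a shape. At a crystalline place, the pieces at $x_0$ satisfy
\begin{equation}\label{eq:generic}
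 \Hom(\gr_i,\gr_j(1))=0\quad\text{for $i<j$, over every finite extension of $K'_v$.}
\end{equation}
Indeed, either the Hodge--Tate weights of the two pieces differ by at least $2$, or they are potentially crystalline and pure, with motivic weights differing by $w$ or $2w$.

Call a point of $\cR$ \emph{pro-automorphic} for the datum if the determinant of $\rho\otimes\eta$, together with the characters of inertia on its one-dimensional pieces, defines a point of $\TT^1_\emptyset$ for these shapes. This is a closed condition.

\begin{lemma}\label{lem:notauto}
The point $x_0$ is not pro-automorphic for any datum.
\end{lemma}

\begin{proof}
Otherwise it would give a point of $\TT^1_\emptyset$ over a finite-order point of $\Lambda$. By (H1), this comes from an automorphic representation of a definite unitary group. At a good split place, we would obtain a unitary unramified representation of a general linear group. Its Satake parameters would have absolute values $q_v^{x}$, with $x$ taking exactly the values $-w/2$, $0$ and $w/2$.

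By Tadi\'c's classification \cite{Tad}, the exponents of a unitary unramified representation are a union of strings with step $1$, each centred in $(-\frac12,\frac12)$. Since $w\ge3$, the string containing $w/2$ also contains $w/2-1$, which is none of our three values.
\end{proof}

By Noether normalisation and Baire's theorem, countably many proper closed subsets cannot cover the $\Qb$-points of $\cR$. So we can choose a $\Qb$-point $y$ such that:
\begin{enumerate}[(1)]
 \item $y$ is not pro-automorphic for any datum;
 \item \eqref{eq:generic} holds at $y$, for every datum;
 \item $y$ is injective on the ring generated by the matrix entries of a countable dense subgroup of $\rho(G_K)$.
\end{enumerate}
By (3) and Proposition \ref{prop:monodromy}, $\rho_y$ is connected.

\subsection{A very general point is automorphic}

We now contradict (1), which will prove Theorem \ref{thm:sha}. We enlarge $K$ several times, always keeping $\zeta_p\notin K$.

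\subsubsection*{A symplectic residual representation}
The representation $\rho_0$ extends to $G_F$, with a pairing of the same type and multiplier as that of $W$. If this pairing is alternating, let $\sigma=1$. Otherwise let $\sigma$ be attached to a $p$-ordinary newform with trivial character and a Steinberg prime, of weight at least $w+3$. Such forms exist in arbitrarily large weight, by Hida theory. So we may assume that $\ad^0\sigma$ does not occur in $\ad\rho_y$.

In both cases $\rho_y\otimes\sigma$ is connected, by Goursat's lemma, and its dimension $N$ is even. Moreover $\rho_0\otimes\sigma$ is symplectic on $G_{K^+}$, with totally odd multiplier. By \cite[Lemma A.2.5]{BLGGT} there is an algebraic character $\psi$ such that $\varrho=\rho\otimes\sigma\otimes\psi$ has multiplier $\epsilon^{1-N}$.

The multiplier of the reduction of $\rho_0\otimes\sigma$ differs from $\bar\epsilon^{1-N}$ by a totally even character. Replace $K^+$ by the field this character cuts out; our choice of $k_0$ ensures that $\zeta_p\notin K$. We now use \cite[Theorem 3.1.2]{BLGGT}. It states that any symplectic residual representation with this multiplier, reducible or not, arises from an ordinary polarised cuspidal representation over a totally real extension, which can be chosen disjoint from $K(\zeta_p)$. The representation constructed there, from the Dwork family, is Steinberg above $p$, so its Galois representation is connected. After base change to $K$ and a finite-order twist, it gives a representation $\Pi_0$ as in Theorem \ref{thm:ordinary}, with the same semisimplified reduction as $\varrho_y$.

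Apply Theorem \ref{thm:ordinary} to $\Pi_0$, prescribing the monodromy classes of $\varrho_y$. Take $m_0$ to exceed the spread of the Hodge--Tate weights of $\varrho_{x_0}$ by at least $w+2$. We obtain a connected automorphic representation $\Pi$. By Lemma \ref{lem:lattice}, we may assume that $\Pi$ and $\varrho_y$ have equal reductions.

\subsubsection*{Matching the local conditions at $p$}
Choose $K_1/K$ as before Lemma \ref{lem:tensor}. At each $v\mid p$, replace $\varrho_{x_0}$ by its associated graded, and replace $W$ by a sum of crystalline characters on the same component of the crystalline lifting ring if $v$ is crystalline. This gives $N$ de Rham characters of $G_v$.

By \cite[Lemma A.2.5]{BLGGT} there are algebraic characters $\theta,\theta'$ of $G_{K_1}$, with $\theta\theta^c=\theta'\theta'^c=\epsilon^{N-N^2}$, having the following Hodge--Tate weights at the $N$ places above each $v$:
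\begin{itemize}
 \item for $\theta$, those of the $N$ diagonal characters of $\Pi|_{G_v}$;
 \item for $\theta'$, those of the $N$ characters just described.
\end{itemize}
We order these so that both characters are increasing. Twisting $\theta'$ by a Teichm\"uller lift, we may assume that $\bar\theta=\bar\theta'$. Put
\[ r_1=\varrho_y\otimes\Ind\theta,\qquad r_2=\Pi\otimes\Ind\theta' . \]
These have dimension $N^2$, multiplier $\epsilon^{1-N^2}$, and equal reductions. They are large by Lemma \ref{lem:tensor}. By base change and automorphic induction \cite{AC}, $r_2$ is automorphic.

We check that Lemma \ref{lem:locallink} applies at every place. Away from $p$, the monodromy operators are conjugate by construction. At $v\mid p$ we use the shape attached to $\eta=\sigma\otimes\psi\otimes\Ind\theta$. The representation $r_2$ has a flag with these block sizes and weights: filter $\Pi$, and group the $N$ characters coming from $\theta'$ into blocks. It is potentially crystalline, since $m_0\ge2$, and it is pure. So it satisfies \eqref{eq:generic}, as does $r_1$ at the crystalline places, by (2).

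It remains to compare the blocks of size $n$. Since $\cR$ is a domain and crystalline lifting rings have regular generic fibre, the middle piece of $\rho_y$ lies on the same component as $W$. So each such block of $r_1$ potentially lies on the same component as a sum of crystalline characters. These characters have the same weights as those making up the corresponding block of $r_2$, so potentially they differ only by unramified twists. The two blocks therefore potentially lie on a common component.

\subsubsection*{Conclusion}
Apply \S\S\ref{sec:link}--\ref{sec:patch} to $r_1$ and $r_2$, with a base change so large that the conclusion of Lemma \ref{lem:locallink} holds and $r_2$ is crystalline above $p$. Then $b_1$ and $b_2$ extend to points of $B^1$, and $y_i$, $\fl_i$, $\fp$ extend to $R^1$. There is a unique component $\cC_0$ of $\Spec B^1$ through $b_2$. It has the expected dimension, and it contains $b_1$.

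The automorphic representation giving $r_2$ is unramified and generic above $p$. Partitioning its Satake parameters according to the flag gives an ordinary vector of parahoric level. So $y_2$ lies in $Z^1$, by (H4) and Proposition \ref{prop:Z}(b). It is good, by purity at $v_a$.

By Proposition \ref{prop:Z}(c), some component $\cC$ through $y_2$ lies in $Z^1$. It lies over $\cC_0$. By Lemma \ref{lem:components}(b) it contains $\fl_2$, and hence $\fp$. On the other hand, by going-down, $\fl_1$ lies on a component over $\cC_0$, and this also passes through $\fp$. By Lemma \ref{lem:components}(c) the two components coincide. Hence $y_1\in\cC$.

Proposition \ref{prop:Z}(e) now shows that $y$ is pro-automorphic. This contradicts (1), and proves Theorem \ref{thm:sha}.\qed

\subsection{Vanishing of $H^2$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n=1$, then $V(j)$ is a finite-order twist of $\epsilon^{j-h}$, and the result is Soul\'e's theorem. Let $n\ge2$, and put $W=V^\vee(1-j)$. This is a twist of $V$ by an algebraic character, so it satisfies (i)--(iii), and its Hodge--Tate weights are positive. Poitou--Tate duality gives an exact sequence
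\[ \bigoplus_{v\in S}H^0(F_v,W)\to H^2(G_{F,S},V(j))^\vee\to H^1(G_{F,S},W)\to\bigoplus_{v\in S}H^1(F_v,W). \]
The last map is injective by Theorem \ref{thm:sha}. For $v\mid p$ we have $H^0(F_v,W)=0$, since $0$ is not a Hodge--Tate weight. For $v\nmid p$, purity shows that every Frobenius eigenvalue has weight at least $w-(n-1)\ge2$, so again $H^0(F_v,W)=0$.
\end{proof}

The injectivity of the last map and the vanishing of the first term can both be checked over a finite extension of $F$. So it is enough for the hypotheses of Theorem \ref{thm:main}, including automorphy, to hold over some totally real extension.

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
By the K\"unneth formula, $H^i(\Ell^k_{\overline F},\Q_p)$ is a sum of Tate twists of representations $\Sym^mH^1(\Ell_{\overline F},\Q_p)$, with Hodge--Tate weights in $[0,i]$. Each is automorphic over a totally real extension \cite{BLGHT}. Condition (i) follows from Serre's open image theorem, and (iii) holds because odd symmetric powers are symplectic. At a place of potentially multiplicative reduction, $H^1$ is ordinary. At a place of potentially good reduction it is potentially Barsotti--Tate, hence potentially diagonalisable \cite[Lemma 4.4.1]{GK}. Both properties pass to symmetric powers, which gives (ii).
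\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almostall}]
For all but finitely many $p$, the representation is in the Fontaine--Laffaille range, so (ii) holds \cite[Lemma 1.4.3]{BLGGT}. In both cases the monodromy group contains a principal $\SL_2$. This gives (i), and also (iii), since it forces the pairing to be alternating when $n$ is even. Finally, symmetric powers of a non-CM Hilbert newform are automorphic over a totally real extension \cite[Theorem 5.4.1]{BLGGT}.
\end{proof}

\end{document}
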